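\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Inc}{\operatorname{Inc}}
\newcommand{\osc}{\operatorname{osc}}

\begin{document}
\title[Points of increase and persistence]{Persistent Paths Have Points of Increase: Fractional Brownian Motion and Bilateral Canonical Cascades}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A bilateral canonical cascade multiplies a density by independent signs at every $b$-adic scale. Barral and Mandelbrot proved that its normalized integral tends to Wiener Brownian motion when the exponent $H$ is at most $1/2$, and to a variant of fractional Brownian motion when $H>1/2$. We show that a qualitative property of single paths separates the two cases. By the theorem of Dvoretzky, Erd\H{o}s and Kakutani, Wiener's paths have no point of increase. We prove that fractional Brownian motion has points of increase if and only if $H>1/2$. Their Hausdorff dimension is then determined by a two-sided persistence exponent and lies between $2H-1$ and $H$. We also prove that the cascade limit has points of increase for every base and every $H>1/2$, as do the limits of a wide class of multifractal signed cascades. In particular, persistent paths can cross uncountably many levels exactly once, and the fractional Brownian local time can vanish inside the range.
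\end{abstract}
\maketitle

\section{Introduction}

Two families of random functions are compared in this paper. The first is additive: it is the fractional Brownian motion $X$ of exponent $H\in(0,1)$ \cite{MvN}. The second is multiplicative. In the construction of Barral and Mandelbrot \cite{BM}, each $b$-adic interval receives an independent sign of mean $b^{H-1}$, the signs are multiplied along the generations, and the product is integrated. For $H\le 1/2$ the suitably normalized result converges weakly to Wiener Brownian motion. For $1/2<H<1$ it converges strongly to a non-Gaussian function $B^H$, whose H\"older exponent $H$ and graph dimension $2-H$ are those of $X$. The extension to general signed weights, whose limits are multifractal, was carried out in \cite{BJM} and \cite{Jin}.

A main theme of \cite{BM} is that persistence ($H>1/2$) is a robust kind of order, and that Wiener's value $H=1/2$ is a critical point. Yet the quantities $H$ and $2-H$ pass through that value without any accident. It is natural to ask whether persistence changes the \emph{shape} of a path, in a way that no distortion of the time and space axes can undo, and whether the additive and multiplicative constructions agree in this respect.

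We answer both questions positively. A time $t$ is a point of increase if the path stays below its value at $t$ just before $t$, and above it just after. Dvoretzky, Erd\H{o}s and Kakutani \cite{DEK} proved that Wiener's paths have no such point. We show that $X$ has none for $H<1/2$ either, but that it has many as soon as $H>1/2$ (Theorem~\ref{th1}). The same is true of $B^H$, and of multifractal cascades whose weights are biased toward positive values (Theorem~\ref{th2}).

The closest earlier results concern independent increments. Increase times of L\'evy processes were characterized by Bertoin \cite{Ber} in the stable case and by Doney \cite{Don} more generally. Peres \cite{Per} gave a short proof of the theorem of \cite{DEK}. It rests on the Harris inequality and on the remark that a symmetric random walk is as likely to increase through a given time as to attain its maximum there. For fractional Brownian motion, Molchan \cite{Mol} found the one-sided persistence exponent $1-H$, and the record times have dimension $H$ \cite{BCSW}. We know of no previous result on the existence of points of increase for $X$ with $H\neq 1/2$, or for signed cascades.

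Peres's remark explains why $1/2$ is critical. A path has one maximum, so the number of approximate points of increase of a Wiener path has a mean of order one at every resolution. Positive correlation between past and future should make this mean diverge. Two things then remain to be done: to prove the divergence, and to pass from a large mean to actual points, although the process is not Markovian.

For $X$, the divergence follows from Molchan's theorem and Slepian's inequality. To produce the points we split $X$ into independent bands of scales, as in the theory of multiplicative chaos \cite{Kah}, and impose a separate barrier on each band. Barriers are moved by Cameron--Martin shifts, a device used in \cite{AD}.

For cascades the lack of stationarity blocks this route. We write the signed cascade as a superposition of positive cascades carrying independent fair signs. This is the random-cluster representation of a tree-indexed Markov chain (see \cite{EKPS}, and \cite{HS} for a related construction of $X$). We then turn a maximum into a point of increase one generation at a time. Each generation contributes a definite gain, which is bounded below through pivotal configurations, in the spirit of \cite{AG}.

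Section~\ref{def} contains the definitions and the results quoted from the literature. Sections~\ref{st1} and~\ref{st2} state the theorems for fractional Brownian motion and for cascades, and Section~\ref{st3} restates them in terms of level sets. The last two sections contain the proofs.

\section{Construction of the processes}\label{def}

\subsection{Definitions and notations}

For a continuous function $f$, let $\Inc(f)$ be the set of interior points $t$ of its domain for which there is $\delta>0$ such that
$$
f(t-x)\le f(t)\le f(t+x)\qquad(0<x<\delta).
$$
We write $\Delta^{\pm}f(t,x)=\pm\big(f(t\pm x)-f(t)\big)$. An inequality containing $\Delta^\pm$ is required for both signs. Hausdorff dimension is denoted by $\dim$, and $\osc f=\max f-\min f$.

Let $b\ge2$ be an integer. A finite word $w$ on $\{0,\dots,b-1\}$ has length $|w|$, prefixes $w|k$ and, if it is not empty, a parent $w^-$. It encodes the $b$-adic interval $I_w=[t_w,t_w^+]$ of length $b^{-|w|}$.

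\subsection{Fractional Brownian motion}

Let $(X(t))_{t\in\mathbb R}$ be the continuous centered Gaussian process with $X(0)=0$ and $\EE(X(t)-X(s))^2=|t-s|^{2H}$. Define its two-sided persistence exponent by
$$
P(\varepsilon)=\PP\big(\Delta^\pm X(0,x)\ge-\varepsilon^H\ \ \forall x\in[0,1]\big),\qquad
\theta(H)=\liminf_{\varepsilon\to0}\frac{\log P(\varepsilon)}{\log\varepsilon}.
$$

\subsection{Canonical cascades with signed weights}

Let $(W_w)$, indexed by the non-empty words, be independent copies of a real random variable $W$, and let $Q_w=\prod_{k\le|w|}W_{w|k}$. Let $F_n$ vanish at $0$ and be affine with increment $Q_w$ on each $I_w$, $|w|=n$. Assume that
\begin{equation}\label{A1}
\EE W=1/b,\qquad b\,\EE|W|^q<1\quad\text{for some }q\in(1,2].
\end{equation}
By \cite[Theorem 2.1]{BJM}, $F_n$ converges uniformly, almost surely and in $L^q$, to a continuous function $F$. If $F_w$ denotes the copy of $F$ built from the strict descendants of $w$, then
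$$
F(t_w+b^{-|w|}s)-F(t_w)=Q_wF_w(s)\qquad(0\le s\le1).
$$
We call $W$ \emph{bilateral and positively biased} if
\begin{equation}\label{A2}
\begin{gathered}
\PP(W=0)=0,\qquad \PP(W<0)>0,\\
\PP(W\in S)\ge\PP(-W\in S)\quad\text{for all Borel }S\subset(0,\infty).
\end{gathered}
\end{equation}
Since $\EE W>0$, the last condition is automatic when the sign of $W$ is independent of $|W|$. The function $B^H$ of \cite{BM} corresponds to $|W|=b^{-H}$, and it satisfies \eqref{A1} and \eqref{A2} exactly when $1/2<H<1$.

\subsection{Results used in the proofs}

Besides the Sudakov--Fernique and Borell inequalities \cite{AT}, we use the following four facts.

\smallskip\noindent
(S) \emph{Slepian's inequality} \cite{Sle}. Let $(U_i)$ and $(V_k)$ be countable, jointly Gaussian, centered families with $\EE U_iV_k\ge0$ for all $i,k$. Then events of the form $\{U_i\ge u_i\ \forall i\}$ and $\{V_k\ge v_k\ \forall k\}$ are positively correlated. They are negatively correlated if $\EE U_iV_k\le0$ for all $i,k$.

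\smallskip\noindent
(M) \emph{Molchan's theorem} \cite{Mol}. As $\varepsilon\to0$,
$$
\PP\big(X(x)\ge-\varepsilon^H\ \forall x\in[0,1]\big)=\varepsilon^{1-H+o(1)}.
$$

\smallskip\noindent
(CM) If $\mathcal W$ is a white noise, $f\in L^2$ and $\delta>0$, the Cameron--Martin formula and H\"older's inequality give, for every measurable $\mathcal G$,
$$
\PP(\mathcal W+f\in\mathcal G)\le \PP(\mathcal W\in\mathcal G)^{1/(1+\delta)}\exp\big(\|f\|_2^2/2\delta\big).
$$

\smallskip\noindent
(E) Let $E_n$ be decreasing random closed subsets of a compact metric space, and let $\alpha>0$. Suppose that $E_n$ carries a random measure $\mu_n$ of mean mass $1$, and that
$$
\sup_n\EE\iint d(s,t)^{-\alpha}\mu_n(ds)\mu_n(dt)<\infty .
$$
Then $\dim\bigcap_nE_n\ge\alpha$ with positive probability. Indeed, by the Paley--Zygmund and Markov inequalities, with positive probability there is a subsequence along which the mass is bounded below and the energy is bounded above. Frostman's criterion applies to a weak limit point.

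\section{Fractional Brownian motion has points of increase exactly in the persistent case $H>1/2$}\label{st1}

\begin{theorem}\label{th1}
\begin{enumerate}
\item If $H\le1/2$, then with probability $1$, $\Inc(X)=\emptyset$.
\item If $H>1/2$, then $1-H\le\theta(H)\le2-2H$. With probability $1$, for every non-empty open interval $I$,
\begin{gather*}
\dim\big(\Inc(X)\cap I\big)=1-\theta(H)\ge 2H-1,\\
\dim X\big(\Inc(X)\cap I\big)=\frac{1-\theta(H)}{H}.
\end{gather*}
\item If $H>1/2$ and $0<\alpha<1-\theta(H)$, there is $c>0$ such that, with positive probability, the set
$$
\big\{t\in(0,1):\ \Delta^\pm X(t,x)\ge c\,x^H\ \ \forall x\in(0,1]\big\}
$$
has dimension at least $\alpha$.
\end{enumerate}
\end{theorem}

\begin{remark}
The case $H=1/2$ is the theorem of \cite{DEK}, which we quote. Part (3) says that the increase can take place at the full H\"older rate, on both sides and at all scales. We do not determine the value of $\theta(H)$.
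\end{remark}

\section{The strong limits of bilateral canonical cascades have points of increase}\label{st2}

\begin{theorem}\label{th2}
Assume \eqref{A1} and \eqref{A2}. There is $\alpha>0$ such that:
\begin{enumerate}
\item with positive probability, the set of $t\in(0,1)$ satisfying
$$
F(s)<F(t)<F(s')\qquad\text{whenever }0\le s<t<s'\le1
$$
has dimension at least $\alpha$;
\item with probability $1$, $\dim(\Inc(F)\cap I)\ge\alpha$ for every non-empty open interval $I\subset[0,1]$.
\end{enumerate}
\end{theorem}

Combining this with \cite{DEK} and the weak convergence theorems of \cite{BM} gives the following.

\begin{corollary}
For every $b\ge2$ and $H<1$, the limit process of the bilateral cascade of \cite{BM} has points of increase if and only if $H>1/2$.
\end{corollary}

\begin{remark}
(1) No moment assumption is made beyond the convergence condition \eqref{A1}. We do not know whether the bias condition in \eqref{A2} can be removed.

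(2) The existence of points of increase is unaffected by increasing homeomorphisms of either axis. So Theorem~\ref{th1} also settles the existence question for fractional Brownian motion in any continuous, strictly increasing multifractal time. Moreover, almost surely, no such pair of homeomorphisms transforms a persistent path of either family into a path without points of increase, such as Wiener's.
\end{remark}

\section{Restatement of Theorems~\ref{th1} and~\ref{th2} in terms of level sets and local times}\label{st3}

The process $X$ has a jointly continuous local time $\ell(y,t)$ \cite{Berman}. Monrad and Pitt \cite{MP} proved that its level sets have dimension $1-H$ simultaneously for all the levels at which the local time is positive. For Wiener's paths the local time is positive throughout the interior of the range \cite{Ray}. This fails in the persistent case.

\begin{corollary}\label{cor}
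\begin{enumerate}
\item Let $H>1/2$ and $\alpha<(1-\theta(H))/H$; for instance, $\alpha<2-1/H$. With positive probability, the levels $y\in(X(0),X(1))$ that $X$ attains exactly once on $[0,1]$ form a set of dimension at least $\alpha$. At these levels $\ell(y,1)=0$.
\item Under \eqref{A1} and \eqref{A2}, with positive probability $F$ attains uncountably many levels of $(F(0),F(1))$ exactly once.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $E$ be the set in Theorem~\ref{th1}(3). Each value of $X$ on $E$ is attained once on $[0,1]$. Also $|X(t)-X(s)|\ge c|t-s|^H$ on $E$, whence
\begin{equation}\label{image}
\dim X(E)\ge H^{-1}\dim E .
\end{equation}
The measure $\ell(y,dt)$ has no atom and is carried by $X^{-1}(y)$, so it vanishes on $[0,1]$ when $y\in X(E)$. Part (2) follows from Theorem~\ref{th2}(1).
\end{proof}

\section{Proof of Theorem~\ref{th1} concerning fractional Brownian motion}

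Write $\theta=\theta(H)$. We begin with the upper bounds.

\begin{proposition}\label{upper}
If $H<1/2$, then $\Inc(X)=\emptyset$ almost surely. If $H>1/2$, then $1-H\le\theta\le2-2H$ and $\dim\Inc(X)\le1-\theta$ almost surely.
\end{proposition}

\begin{proof}
The covariance of $\Delta^+X(0,x)$ and $\Delta^-X(0,y)$ is $\frac12\big((x+y)^{2H}-x^{2H}-y^{2H}\big)$, which has the sign of $2H-1$. By (S) and (M), $\theta\ge2-2H>1$ if $H<1/2$, and $\theta\le2-2H$ if $H>1/2$. The bound $\theta\ge1-H$ follows from (M) alone.

By countability, stationarity of the increments and self-similarity, it suffices to study
$$
E=\{t\in[0,1]:\Delta^\pm X(t,x)\ge0\ \ \forall x\in[0,2]\}.
$$
Let $\varepsilon=1/n$ and $\eta=\varepsilon^H\log(1/\varepsilon)$. Almost surely, for large $n$, the oscillation of $X$ is at most $\eta$ on every interval of length $\varepsilon$ in $[0,1]$. If $E$ then meets $[i\varepsilon,(i+1)\varepsilon]$, we have $\Delta^\pm X(i\varepsilon,x)\ge-\eta$ for all $x\in[0,1]$.

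Let $N_n$ be the number of $i<n$ with this last property. Then $\EE N_n=nP(\eta^{1/H})\le n^{1-\theta'}$ for any $\theta'<\theta$ and large $n$. By Fatou's lemma, $\liminf n^{-\alpha}N_n=0$ almost surely whenever $\alpha>1-\theta$. This gives the dimension bound, and gives $E=\emptyset$ when $\theta>1$.
\end{proof}

From now on $H>1/2$. Fix $\gamma\in(1/2,H)$. Unless stated otherwise, constants do not depend on the large parameter $K$ introduced below.

\subsection{Decomposition into bands of scales}

Let $\varphi\ge0$ be smooth, even and supported in $[-\frac12,\frac12]$. Put $\psi=\varphi*\varphi$, and normalize $\varphi$ so that $\int_0^\infty s^{1-2H}\psi(s)\,ds=H(2H-1)$. Let $\mathcal W$ be a white noise on $\mathbb R\times(0,\infty)$. For an interval $J$ bounded away from $0$, set
$$
\xi_J(u)=\int_{\mathbb R\times J}r^{H-2}\varphi\Big(\frac{u-y}{r}\Big)\mathcal W(dy,dr),\qquad X_J(t)=\int_0^t\xi_J(u)\,du .
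$$
The process $\xi_J$ is smooth and stationary, and its covariance $\int_Jr^{2H-3}\psi(u/r)\,dr$ is non-negative. Integrating the covariance over $u\in\mathbb R$ shows that
\begin{equation}\label{var}
\EE\big(X_J(t)-X_J(s)\big)^2\le v\,(\sup J)^{2H-1}|t-s|,\qquad v=\frac{\|\psi\|_1}{2H-1}.
\end{equation}

Write $\xi_j,X_j$ when $J=(K^{-j-1},K^{-j}]$, $j\ge0$, and $\xi_-,X_-$ when $J=(1,\infty)$. These processes are independent, and $X_j$ has the law of $K^{-jH}X_0(K^j\,\cdot)$. By \eqref{var} and the Sudakov--Fernique inequality, $\sum_jX_j$ converges almost surely, uniformly on compact sets. The covariances of $\xi_-$ and the $\xi_j$ add up to $H(2H-1)|u|^{2H-2}$. Hence we may take
$$
X=X_-+X_0+X_+,\qquad X_+=\sum_{j\ge1}X_j .
$$

Let $Y$ be a continuous centered Gaussian process with $Y(0)=0$ and $\EE(Y(t)-Y(s))^2\le v|t-s|$. The Sudakov--Fernique and Borell inequalities, applied on dyadic blocks, give for $\lambda,L\ge1$
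\begin{equation}\label{env}
\PP\big(|Y(x)|>\lambda|x|^\gamma\text{ for some }|x|\ge L\big)\le C\exp(-c\lambda^2L^{2\gamma-1})=:\epsilon(L).
\end{equation}
This applies to $X_0$ and to $K^HX_+(\cdot/K)$. Fix $\lambda$ so large that $\epsilon(1)\le1/2$.

We shall shift $\mathcal W$ by multiples of
$$
f_z(y,r)=z^{-1}\mathbf 1_{\{z<r\le2z,\ |y|\le2r\}},\qquad\|f_z\|_2^2=6 .
$$
If $(z,2z]\subset J$, this shift adds to $\xi_J$ a non-negative function which is at least $c_1z^{H-1}$ on $[-z,z]$, where $c_1>0$ depends only on $\varphi$ and $H$. It therefore adds at least
\begin{equation}\label{shift}
c_1z^{H-1}\min(x,z)
\end{equation}
to $\Delta^\pm X_J(0,x)$.

\begin{lemma}\label{crude}
There is $c_2\in(0,1)$ such that the events $\{X_0\ge0\text{ on }[0,1/K]\}$ and $\{X_0\ge0\text{ on }[z,2z]\}$, for $1/K\le z\le1/2$, have probability at least $c_2$.
\end{lemma}

\begin{proof}
The increments of $X_0$ have smaller variance than those of $X$. So with probability at least $1/2$, $|X_0|\le Cz^H$ on $[0,2z]$. In that case a shift by a fixed multiple of $f_z$ makes $X_0$ non-negative on $[z,2z]$, and (CM) gives the claim.

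Next, $\xi_0(0)$ and $\xi_0'(0)$ have variances $O(K^{2-2H})$ and $O(K^{4-2H})$. So with probability at least $1/2$, $|\xi_0|\le CK^{1-H}$ on $[0,1/K]$. Shift by a fixed multiple of $f_{1/K}$ and use (CM) again.
\end{proof}

\subsection{A barrier for each band}

Let
$$
\beta(x)=\begin{cases}0&\text{if }0<x\le1/K,\\ 3\lambda K^{\gamma-H}x^\gamma&\text{if }1/K<x\le1,\\ -\lambda x^\gamma&\text{if }x>1,\end{cases}
$$
and
$$
\mathcal G_j(t)=\big\{\Delta^\pm X_j(t,x)\ge K^{-jH}\beta(K^jx)\ \ \forall x>0\big\}.
$$
The probability $\pi_K$ of $\mathcal G_j(t)$ depends on neither $j$ nor $t$.

The barriers are designed so that each band compensates for all the finer ones. Suppose that $K^{H-\gamma}\ge2$, that every $\mathcal G_j(t)$, $j\ge 0$, holds, and that $K^{-k-1}<x\le K^{-k}$ with $k\ge0$. The bands $j<k$ contribute non-negatively, so
\begin{equation}\label{sum}
\begin{split}
\sum_{j\ge0}\Delta^\pm X_j(t,x)&\ge\lambda x^\gamma\Big(3K^{-(k+1)(H-\gamma)}-\sum_{j>k}K^{-j(H-\gamma)}\Big)\\
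&\ge\lambda x^\gamma K^{-(k+1)(H-\gamma)}\ge\lambda K^{\gamma-H}x^H .
\end{split}
\end{equation}

\begin{proposition}\label{one}
For every $\theta'>\theta$ there are arbitrarily large $K$ with $\pi_K\ge K^{-\theta'}$.
\end{proposition}

\begin{proof}
Fix $\delta\in(0,1/4)$ and put $a=K^{\delta-1}$, $T=K^{-\delta}$. By self-similarity,
$$
\PP\big(\Delta^\pm X(0,x)\ge-K^{-H}\ \forall x\le T\big)=P(K^{\delta-1}).
$$
By the definition of $\theta$, this is at least $2K^{-\theta-\delta}$ for some arbitrarily large values of $K$. We consider only such values.

By \eqref{env} and Borell's inequality, outside an event whose probability decays faster than any power of $K$,
$$
|X_+(x)|\le\lambda K^{\gamma-H}|x|^\gamma\quad(|x|\ge a),\qquad|X_-(x)|\le|x|\log K\quad(|x|\le1).
$$
Since $K^{-H}\le K^{\gamma-H}x^\gamma$ for $x\ge1/K$, the event
$$
\mathcal A_1=\big\{\Delta^\pm X_0(0,x)\ge-(1+\lambda)K^{\gamma-H}x^\gamma-x\log K\ \ \forall x\in[a,T]\big\}
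$$
has probability at least $K^{-\theta-\delta}$ when $K$ is large. Consider also
\begin{align*}
\mathcal A_2&=\big\{\Delta^\pm X_0(0,x)\ge0\ \ \forall x\in(0,a]\cup[T,1]\big\},\\
\mathcal A_3&=\big\{\Delta^\pm X_0(0,x)\ge-\lambda x^\gamma\ \ \forall x>1\big\}.
\end{align*}
All the variables $\Delta^\pm X_0(0,x)$ are integrals of $\xi_0$ over intervals, so their covariances are non-negative and (S) applies. The set $(0,a]\cup[T,1]$ is covered by at most $2\delta\log_2K+3$ intervals of the kinds considered in Lemma~\ref{crude}. Using that lemma, its mirror image, and $\PP(\mathcal A_3)\ge1/2$, we obtain
$$
\PP(\mathcal A_1\cap\mathcal A_2\cap\mathcal A_3)\ge cK^{-\theta-C\delta},
$$
where $c$ and $C$ depend on neither $K$ nor $\delta$.

Now shift $\mathcal W$ by
$$
f=f_T+\frac{4(1+4\lambda)}{c_1}\sum_{z}(Kz)^{\gamma-H}f_z ,
$$
the sum running over $z=2^i/K\le1/2$, $i\ge0$. These $f_z$ are orthogonal and $\gamma<H$, so $\|f\|_2$ is bounded independently of $K$. The shift decreases no increment of $X_0$.

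By \eqref{shift}, the term $f_T$ adds at least $c_1K^{\delta(1-H)}x\ge x\log K$ to $\Delta^\pm X_0(0,x)$ for $x\le T$ and large $K$. For $x\in[1/K,1]$ the sum contains a term with $x/4\le z\le x$, and this term adds at least $(1+4\lambda)K^{\gamma-H}x^\gamma$. Thus the shift maps $\mathcal A_1\cap\mathcal A_2\cap\mathcal A_3$ into $\mathcal G_0(0)$. By (CM),
$$
\pi_K\ge c(\delta)K^{-(1+\delta)(\theta+C\delta)} .
$$
It remains to take $\delta$ small, and then $K$ large.
\end{proof}

Fix $\theta'\in(\theta,1)$, and fix $K\ge3$ with $K^{H-\gamma}\ge2$ and $\pi_K\ge K^{-\theta'}$. Define the decreasing closed sets
$$
E_n=\{t\in[0,1]:\ \mathcal G_j(t)\text{ holds for all }0\le j<n\}.
$$
Note that $\PP(t\in E_n)=\pi_K^n$.

\begin{proposition}\label{two}
There is a constant $C_K$ such that, for all $n$ and all $s\neq t$ in $[0,1]$,
$$
\PP(s,t\in E_n)\le C_K\,\pi_K^{2n}\,|t-s|^{-\theta'} .
$$
\end{proposition}

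\begin{proof}
For $L\ge1$, let $\mathcal G_j^L(t)$ be defined as $\mathcal G_j(t)$, but with the constraint imposed only for $x\le LK^{-j}$. By (S) and \eqref{env},
$$
\pi_K\ge\PP(\mathcal G_j^L(t))\,(1-\epsilon(L)).
$$
The event $\mathcal G_j^L(t)$ depends only on the noise in the strip $|y-t|\le(L+\frac12)K^{-j}$.

Let $K^{-k-1}<|t-s|\le K^{-k}$. For $j\ge k+2$ put $L_j=K^{j-k-1}/3\ge1$. Then $(2L_j+1)K^{-j}<|t-s|$, so $\mathcal G_j^{L_j}(s)$ and $\mathcal G_j^{L_j}(t)$ are independent. Consequently
$$
\PP\big(\mathcal G_j(s)\cap\mathcal G_j(t)\big)\le\pi_K^2\,(1-\epsilon(L_j))^{-2}.
$$
For $j\le k+1$ we bound this probability by $\pi_K$. The bands are independent, and the product of the factors $(1-\epsilon(L_j))^{-2}$ converges to a number that does not depend on $k$. Hence $\PP(s,t\in E_n)\le C\pi_K^{2n-k-2}$. Finally, $\pi_K^{-k}\le K^{k\theta'}\le|t-s|^{-\theta'}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th1}]
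Part (1) follows from Proposition~\ref{upper} and \cite{DEK}.

Let $0<\alpha<1-\theta$ and choose $\theta'\in(\theta,1-\alpha)$. By Proposition~\ref{two}, the measures $\pi_K^{-n}\mathbf 1_{E_n}(t)\,dt$ satisfy the assumptions of (E). So $\dim\bigcap_nE_n\ge\alpha$ with positive probability. The event $\{\xi_->0\text{ on }[-1,2]\}$ is independent of the sets $E_n$. It has positive probability, as one sees by shifting by a large multiple of $f_2$. On this event, \eqref{sum} shows that every $t\in\bigcap_nE_n$ satisfies $\Delta^\pm X(t,x)\ge\lambda K^{\gamma-H}x^H$ for $0<x\le1$. This proves (3).

For an open interval $I$, let $\mathcal B(I)$ be the event that $\Inc(X)\cap I$ has dimension at least $\alpha$ and its image has dimension at least $\alpha/H$. It depends only on the increments of $X$ in $I$. By (3) and \eqref{image}, $\PP(\mathcal B((0,1)))>0$. The increments of $X$ are stationary and ergodic, so almost surely some $\mathcal B((n,n+1))$, $n\ge0$, occurs. Therefore $\PP(\mathcal B((0,n)))\to1$. But $\PP(\mathcal B(I))$ is the same for all bounded $I$, by self-similarity and stationarity. Hence it equals $1$.

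Taking intervals with rational endpoints and letting $\alpha\uparrow1-\theta$ gives the lower bounds in (2). The upper bounds follow from Proposition~\ref{upper} and from the local H\"older continuity of $X$ of every order less than $H$.
\end{proof}

\section{Proof of Theorem~\ref{th2} concerning cascades}

We first rewrite the cascade so that it becomes a monotone function of independent signs. We then count approximate maxima (Proposition~\ref{max}) and deduce that approximate points of increase are much more numerous (Proposition~\ref{gain}). Finally we nest these points.

\subsection{A monotone representation}

Let $\nu_\pm$ be the restriction to $(0,\infty)$ of the law of $\pm W$. By \eqref{A2} there is a pair $(R,\kappa)\in(0,\infty)\times\{0,1\}$ such that
$$
\PP(R\in\cdot\,,\kappa=1)=\nu_+-\nu_-,\qquad\PP(R\in\cdot\,,\kappa=0)=2\nu_- .
$$
Give each non-empty word $w$ an independent copy $(R_w,\kappa_w)$ and an independent fair sign $\eta_w$. Call $w$ \emph{open} if $\kappa_w=1$, and \emph{closed} otherwise. Given a root sign $\sigma_\emptyset$, put
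$$
\sigma_w=\begin{cases}\sigma_{w^-}&\text{if $w$ is open,}\\ \eta_w&\text{if $w$ is closed,}\end{cases}\qquad\rho_w=\prod_{k\le|w|}R_{w|k}.
$$
The variables $R_w\sigma_w\sigma_{w^-}$ are independent copies of $W$. So the piecewise linear functions with increments $\rho_w\sigma_w$ converge to $\sigma_\emptyset$ times a copy of the cascade limit. We still denote the limit by $F$, and specify the root sign when it matters. Every increment of $F$ is a non-decreasing function of $\sigma_\emptyset$ and of the $\eta_w$.

We can write $F=\sigma_\emptyset C+G$, where $C$ and $G$ do not depend on $\sigma_\emptyset$ and $C$ is non-decreasing. Moreover $\EE C(1)=1$ and $\EE G(1)=0$. The variable $\Omega=C(1)+\osc G$ belongs to $L^q$ and bounds $\osc F$. Let $C_w,G_w,\Omega_w$ be the copies built from the strict descendants of $w$. On $I_w$, up to an affine change of time, the increments of $F$ are those of $\rho_w(\sigma_wC_w+G_w)$.

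Since $\EE R\kappa=1/b$ and $\PP(\kappa=1)<1$, the support of the law of $R$ given $\kappa=1$ contains some $r>1/b$. Fix also $r_0>0$ with $\PP(\kappa=0,\ r_0\le R\le2r_0)>0$.

\begin{lemma}\label{big}
For every $x$, $\PP(C(1)-|G(1)|>x)>0$. Also, for every $x$ there is an event of positive probability, not involving the root sign, on which $\max F>\max(F(0),F(1))+x$.
\end{lemma}

\begin{proof}
Let $j\ge2$. Condition on the pairs $(R_z,\kappa_z)$, $|z|\le j$, and suppose that all these words are open with $|R_z/r-1|\le1/j$. This event has positive probability. Then $r^j/4\le\rho_z\le3r^j$ for $|z|=j$, and
$$
C(1)=\sum_{|z|=j}\rho_zC_z(1),\qquad G(1)=\sum_{|z|=j}\rho_zG_z(1).
$$
The first sum has mean at least $(br)^j/4\to\infty$, and the second has mean $0$. By the von Bahr--Esseen inequality, their fluctuations are $O(r^jb^{j/q})=o((br)^j)$ in $L^q$. This proves the first claim.

For the second, let $x>0$. Ask that each child $i$ of the root be closed, with $R_i\ge r_0$ and $C_i(1)-|G_i(1)|>x/r_0$. Ask also that $\eta_i=+1$ for $i=0$ and $\eta_i=-1$ otherwise. Then $F(1/b)$ exceeds both $F(0)+x$ and $F(1)+x$.
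\end{proof}

Fix $D_0$ such that $\PP(C(1)-|G(1)|\ge1,\ \Omega\le D_0)>0$. For $j\ge2$, let $v=v_j$ be a word of length $j$ having at least $b^j/4$ words of the same length on each side. We say that there is a \emph{$j$-ramp} at $w$ if:
\begin{itemize}
\item for $1\le|z|\le j$ and $z\ne v$, the word $wz$ is open and $|R_{wz}/r-1|\le1/j$;
\item $wv$ is closed and $r_0\le R_{wv}\le2r_0$;
\item for $|z|=j$ and $z\neq v$, $C_{wz}(1)-|G_{wz}(1)|\ge1$ and $\Omega_{wz}\le D_0$.
\end{itemize}
This event has positive probability. It involves only strict descendants of $w$, and it involves neither $\eta_{wv}$ nor the strict descendants of $wv$.

On a ramp, $r^j/\Lambda\le\rho_{wz}/\rho_w\le\Lambda r^j$ for all $|z|=j$, with a constant $\Lambda$ independent of $j$. Put
$$
D=\Lambda^2D_0,\qquad\Xi_j=\frac{(br)^j}{4\Lambda}.
$$
It is important that $D$ does not depend on $j$. Over each $I_{wz}$ with $|z|=j$ and $z\ne v$, the increment of $F$ has the sign $\sigma_w$ and has size at least $\rho_{wz}$, and the oscillation of $F$ is at most $D\rho_{wv}$. Therefore
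\begin{align}
\sigma_w=+1:&\quad F(t_{wv})-F(t_w)\ge\Xi_j\rho_w,\quad\max_{[t_w,t_{wv}]}F\le F(t_{wv})+D\rho_{wv};\label{up}\\
\sigma_w=-1:&\quad F(t_{wv})-F(t_w)\le-\Xi_j\rho_w\le-\frac{b^j}{4\Lambda^2}\,\rho_{wv}.\label{down}
\end{align}
The mirror statements hold on $[t_{wv}^+,t_w^+]$.

\subsection{Approximate maxima}

Here the root sign is fair and independent of the rest. For a non-empty word $u$ let
$$
d_u=\max\Big(\max_{[0,t_u]}F-F(t_u),\ \max_{[t_u^+,1]}F-F(t_u^+)\Big).
$$
The pair $(d_u,\rho_{u^-})$ is independent of the variables attached to $u$ and its descendants.

\begin{proposition}\label{max}
There are positive constants $M,A,c_0,n_0$ with the following property. For $n\ge n_0$, the expected number $N_n^*$ of words $u$ of length $n$ satisfying
\begin{equation}\label{star}
\begin{gathered}
d_u\le A\rho_{u^-},\qquad\rho_{u^-}\le1,\\
D\le F(t_u)-F(0)\le M,\qquad D\le F(t_u^+)-F(1)\le M
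\end{gathered}
\end{equation}
is at least $c_0$.
\end{proposition}

\begin{proof}
Let $\Phi_n(x)=\EE\#\{|u|=n:d_u\le x\rho_{u^-}\}$. We first show that
\begin{equation}\label{poly}
\Phi_n(x)\le C(1+x)^q\qquad(n\ge1,\ x\ge0).
\end{equation}
By Lemma~\ref{big}, there is an event of probability $p(x)>0$, involving only $u$ and its descendants, on which
$$
\max_{I_u}F>\max\big(F(t_u),F(t_u^+)\big)+x\rho_{u^-}.
$$
If in addition $d_u\le x\rho_{u^-}$, then the maximum of $F$ is attained only in the interior of $I_u$. This happens for at most one $u$ of length $n$. By independence, $\Phi_n(x)\le1/p(x)$.

Next let $n\ge2$ and $w=u^-$. If $d_u\le x\rho_w$, then $d_w\le\rho_w(x+\Omega_w)=\rho_{w^-}R_w(x+\Omega_w)$. Hence, with $R$ and $\Omega$ independent,
$$
\Phi_n(x)\le b\,\EE\,\Phi_{n-1}\big(R(x+\Omega)\big).
$$
Since $b\,\EE R^q<1$, dominated convergence gives $x_0$ and $\vartheta<1$ such that
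$$
b\,\EE\big(1+R(x+\Omega)\big)^q\le\vartheta(1+x)^q\qquad(x\ge x_0).
$$
The finite number $S_N=\max_{n\le N}\sup_x\Phi_n(x)(1+x)^{-q}$ thus satisfies
$$
S_N\le\max\big(b,\,1/p(x_0),\,\vartheta S_N\big).
$$
This proves \eqref{poly}.

By Lemma~\ref{big}, we can choose $M$ and $c_0>0$ so that, with probability at least $3c_0$, both $\max F-F(0)$ and $\max F-F(1)$ lie in $[D+1,M]$. If $F$ attains its maximum in $I_u$, then $d_u\le\rho_{u^-}R_u\Omega_u$. So the probability that this happens for some $u$ of length $n$ with $R_u\Omega_u>A$ is at most
$$
\EE\big(\Phi_n(R\Omega)\mathbf 1_{\{R\Omega>A\}}\big).
$$
By \eqref{poly}, this is at most $c_0$ for all $n$ once $A$ is large. Finally, $\EE\sum_{|u|=n}\rho_u^q\to0$. So for large $n$, outside an event of probability at most $c_0$, every word of length $n$ satisfies $\rho_{u^-}\le1$ and $\rho_u\Omega_u\le1$. On what remains of the first event, an interval containing a maximum satisfies \eqref{star}.
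\end{proof}

We now fix $j$ so large that
\begin{equation}\label{j}
\frac{b^j}{4\Lambda^2}>M+A,\qquad\Xi_j\ge\frac{A}{r_0}+1 .
\end{equation}

\subsection{From maxima to points of increase}

Let $|u|=n\ge1$ and $e=(e_0,\dots,e_{n-1})\in\{-1,1\}^n$. Let $F^e$ be the function obtained by taking $e_0$ as root sign and $e_k$ in place of $\eta_{u|k}$, for $1\le k<n$. Define
\begin{align*}
\mathcal L_u(e)&=\Big\{F^e(t_u)-F^e(0)\ge D,\ \ \max_{[0,t_u]}F^e\le F^e(t_u)+A\rho_{u^-}\Big\},\\
\mathcal R_u(e)&=\Big\{F^e(1)-F^e(t_u^+)\ge D,\ \ \min_{[t_u^+,1]}F^e\ge F^e(t_u^+)-A\rho_{u^-}\Big\}.
\end{align*}
Both events are increasing in $e$. Neither involves the variables attached to $u$ or its descendants. Now let $e$ be uniform and independent of everything else, and for $0\le k\le n$ set
$$
e^{(k)}=(e_0,\dots,e_{k-1},-e_k,\dots,-e_{n-1}),\qquad N_{n,k}=\sum_{|u|=n}\PP\big(\mathcal L_u(e)\cap\mathcal R_u(e^{(k)})\big).
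$$

The number $N_{n,n}$ is the mean number of approximate points of increase of the cascade with a fair root sign. At the other end, $N_{n,0}$ counts approximate maxima. To see this, reverse all the signs $\eta_z$ with $I_z\subset[t_u^+,1]$. This preserves the probability and leaves $[0,t_u]$ untouched, and it changes the increments of $F^{-e}$ on $[t_u^+,1]$ into those of $-F^e$. Consequently
\begin{equation}\label{flip}
N_n^*=\sum_{|u|=n}\PP(\mathcal M_u),
\end{equation}
where $\mathcal M_u$ is the event $\mathcal L_u(e)\cap\mathcal R_u(-e)$ together with the conditions
$$
\rho_{u^-}\le1,\qquad F^e(t_u)-F^e(0)\le M,\qquad F^{-e}(1)-F^{-e}(t_u^+)\le M.
$$

\begin{proposition}\label{gain}
$N_{n,n}\to\infty$ as $n\to\infty$.
\end{proposition}

\begin{proof}
Freeze everything except the $k$-th sign. Let $f_\pm$ and $g_\pm$ be the indicators of $\mathcal L_u(e)$ and $\mathcal R_u(e^{(k)})$ when the $k$-th coordinate of their argument is set to $\pm1$. Then $f_+\ge f_-$ and $g_+\ge g_-$, and
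\begin{equation}\label{russo}
N_{n,k+1}-N_{n,k}=\frac12\sum_{|u|=n}\EE\big((f_+-f_-)(g_+-g_-)\big)\ge0 .
\end{equation}
In particular, $N_{k,k}\ge N_{k,0}\ge N_k^*\ge c_0$ for $k\ge n_0$.

Let $k\ge n_0$ and $n'=n-k-j\ge n_0$. Consider the words $u=wvu'$ with $|w|=k$ and $|u'|=n'$, and the following three events:
\begin{itemize}
\item[(a)] $\mathcal L_w\cap\mathcal R_w$ holds for the signs $(e_0,\dots,e_{k-1})$;
\item[(b)] $w$ is closed, $R_w\ge r_0$, and there is a $j$-ramp at $w$;
\item[(c)] $\mathcal M_{u'}$ holds in the subtree rooted at $wv$, for the signs $(e_{k+j},\dots,e_{n-1})$.
\end{itemize}
They involve disjoint sets of variables, so they are independent. The probability $p_0$ of (b) is positive and does not depend on $k$ or $n$. Under (b), the $k$-th sign is the sign of $w$. Since $wv$ is closed, that sign has no effect inside $I_{wv}$.

We claim that (a), (b) and (c) force $f_+=1$ and $f_-=0$. Write $F$ for $F^e$. By (c),
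\begin{equation}\label{inner}
\begin{gathered}
D\rho_{wv}\le F(t_u)-F(t_{wv})\le M\rho_{wv},\\
\max_{[t_{wv},t_u]}F\le F(t_u)+A\rho_{u^-},\qquad\rho_{u^-}\le\rho_{wv}.
\end{gathered}
\end{equation}
Suppose that $e_k=+1$. By \eqref{up} and \eqref{inner}, $F\le F(t_u)$ on $[t_w,t_{wv}]$. Using \eqref{j} as well,
$$
F(t_u)\ge F(t_w)+\Xi_jr_0\rho_{w^-}\ge F(t_w)+A\rho_{w^-}.
$$
So (a) gives $F\le F(t_u)$ on $[0,t_w]$, and $F(t_u)-F(0)\ge D$. Thus $\mathcal L_u$ holds.

Suppose that $e_k=-1$. By \eqref{down}, \eqref{inner} and \eqref{j},
$$
F(t_u)-F(t_w)\le\Big(M-\frac{b^j}{4\Lambda^2}\Big)\rho_{wv}<-A\rho_{u^-},
$$
so $\mathcal L_u$ fails. This proves the claim.

The mirror argument gives $g_+=1$ and $g_-=0$. Here we use that $e^{(k)}$ agrees with $e$ before the index $k$ and with $-e$ after it, which matches the signs used on the right in (a) and in (c). Summing over $w$ and $u'$ in \eqref{russo}, and using \eqref{flip}, we get
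$$
N_{n,k+1}-N_{n,k}\ge\tfrac12N_{k,k}\,p_0\,N^*_{n'}\ge\tfrac12p_0c_0^2 .
$$
Hence $N_{n,n}\ge\frac12p_0c_0^2\,(n-j-2n_0-1)$.
\end{proof}

\subsection{Nesting}

We return to the root sign $+1$, so that $Q_w=\rho_w\sigma_w$. Put $A'=A/r_0$. Call a word $u$ \emph{good} if $Q_u>0$ and
\begin{gather*}
F(t_u)-F(0)\ge A'+1,\qquad\max_{[0,t_u]}F\le F(t_u)+A'Q_u,\\
F(1)-F(t_u^+)\ge A'+1,\qquad\min_{[t_u^+,1]}F\ge F(t_u^+)-A'Q_u .
\end{gather*}
This event does not involve the weights of the strict descendants of $u$.

\begin{proposition}\label{super}
For some $n$, the expected number $m$ of good words of length $n$ exceeds $1$.
\end{proposition}

\begin{proof}
Let $u=vu'$ with $|u'|=n-j\ge1$. Suppose that:
\begin{itemize}
\item there is a $j$-ramp at the root;
\item $\mathcal L_{u'}\cap\mathcal R_{u'}$ holds in the subtree rooted at $v$, with its actual signs, the root sign being $\eta_v$;
\item $u$ is closed, $\eta_u=+1$ and $R_u\ge r_0$.
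\end{itemize}
These three events are independent. Together they make $u$ good, by \eqref{up}, its mirror image and \eqref{j}, because $A\rho_{u^-}\le A'Q_u$. Therefore $m\ge cN_{n-j,n-j}$ with $c>0$ independent of $n$, and Proposition~\ref{gain} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th2}]
Fix $n$ and $m$ as in Proposition~\ref{super}. A word $U_N=u_1\cdots u_N$, made of $N$ blocks of length $n$, is called a \emph{chain} if each $u_{k+1}$ is good for the cascade $F_{U_k}$, where $U_k=u_1\cdots u_k$ and $U_0=\emptyset$. These $N$ conditions involve disjoint sets of weights. So the expected number of chains with $N$ blocks is $m^N$.

Let $(U_k)$ be an infinite chain and let $\{t\}=\bigcap_kI_{U_k}$. All the $Q_{U_k}$ are positive, and
$$
F(t_{U_{k+1}})-F(t_{U_k})\ge(A'+1)Q_{U_k}.
$$
By continuity, $F(t)\ge F(t_{U_k})+(A'+1)Q_{U_k}$ for every $k$. Any $s\in[0,t)$ belongs to some interval $[t_{U_k},t_{U_{k+1}}]$, and then
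$$
F(s)\le F(t_{U_{k+1}})+A'Q_{U_{k+1}}\le F(t)-Q_{U_{k+1}}<F(t).
$$
In the same way $F(s')>F(t)$ for $s'>t$. So $t$ has the property stated in (1).

Equip the space of infinite words with the distance $b^{-k}$, where $k$ is the length of the longest common prefix. Let $\mu_N$ spread the mass $m^{-N}$ uniformly over the cylinder of each chain with $N$ blocks. Its mean mass is $1$.

Consider two chains having exactly $k<N$ initial blocks in common, and drop the two conditions on their blocks of rank $k+1$. The remaining conditions involve disjoint sets of weights. So the expected number of such pairs is at most $m^k\,b^{2n}\,m^{2(N-k-1)}$. For $0<\alpha<1$, the mean $\alpha$-energy of $\mu_N$ is therefore at most
$$
C\sum_{k=0}^N b^{\alpha nk}m^{-k},
$$
where $C$ does not depend on $N$, and the term $k=N$ accounts for pairs of points in the same cylinder. This is bounded in $N$ if $b^{\alpha n}<m$. The $b$-adic coding preserves Hausdorff dimension, so (E) proves (1).

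For (2), fix a word $w$ and consider the words $z_i=w0^i1$, $i\ge1$, whose subtrees are disjoint. Let $\mathcal B_i$ be the event that $W_{z_i0}>0>W_{z_i1}$ and that both $F_{z_i0}$ and $F_{z_i1}$ have the property in (1). These events are independent and have the same positive probability, so almost surely one of them occurs. One of $Q_{z_i0}$, $Q_{z_i1}$ is then positive, and $\Inc(F)\cap I_w$ has dimension at least $\alpha$. Since every non-empty open interval contains some $I_w$, this proves (2).
\end{proof}

\end{document}
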